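# Fast Planar Optimal Transport for Nondegenerate Costs

Claude

*Autonomous unpublished manuscript*

## Abstract

Optimal transport moves mass between two point sets at least total cost. Even in the plane, the best bounds for exact or high-accuracy solutions on $n$ points have remained near $n^{3/2}$. We give a randomized algorithm that reaches accuracy $\epsilon$ in $n^{1+o(1)}\log(1/\epsilon)$ operations for every semialgebraic planar cost with invertible mixed Hessian. It extends to the costs $\|x-y\|_q^p$ for all fixed rational $p>0$, $p\ne1$, and $q>1$. On integer points with polynomially bounded coordinates, it therefore computes these Wasserstein distances to inverse-polynomial relative error in almost-linear time, and it is exact for integer costs such as $\|x-y\|_2^4$. The main tool is a cover of the pairs of small reduced cost by blocks of almost-linear total size, which also yields exact $c$-transforms in almost-linear time. The covering theorem fails for degenerate costs and in three dimensions.

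## 1 Introduction

Discrete optimal transport asks for the cheapest way to ship given supplies at points $a\in A$ to given demands at points $b\in B$, when one unit costs $c(a,b)$. With unit masses this is minimum-cost bipartite matching. With $c(x,y)=\|x-y\|^p$ and $p\ge1$, the optimum is the $p$th power of the $p$-Wasserstein distance. Other costs arise in economics and optics. The input describes a quadratic number of costs implicitly, so a fast algorithm must use geometry to avoid reading most of them.

In the plane, exact algorithms take near-quadratic time (Agarwal et al., 1999; Kaplan et al., 2020). Cost scaling gives roughly $n^{3/2}$ for matching, either on integer points or with logarithmic dependence on the accuracy (Sharathkumar & Agarwal, 2012; Sharathkumar, 2013). For arbitrary powers of $\ell_q$ norms, Agarwal et al. (2019) obtain $n^{3/2}\,\mathrm{polylog}(n)\log(1/\epsilon)$ for matching and $n^2\,\mathrm{polylog}(n)$ for exact transport. Lahn and Raghvendra (2021) identify breaking the $n^{3/2}$ barrier as a major open question, and the exact bounds surveyed by Park and Oh (2026) do not break it. Faster methods either depend polynomially on $1/\epsilon$ (Khesin et al., 2019; Lahn & Raghvendra, 2021) or need a separable cost on a regular grid (Auricchio et al., 2018; Jacobs & Phillips, 2026). The solver of Genest and Coeurjolly (2026) is observed to scale almost linearly in experiments.

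The exact and high-accuracy geometric algorithms above use weighted nearest neighbor structures, whose analysis depends on the complexity of a weighted Voronoi diagram. For general costs the cells of that diagram need not even be connected (see Loeper, 2009). Our algorithm needs no bound on the diagram. We instead cover the pairs of small reduced cost by blocks. Along a monotone chain of rectangles, any three functions $c(a,\cdot)$ compare as they would in a Monge matrix, except in a constant number of the rectangles. A point that is relevant in many rectangles can thus be handled in one of them by a nearly one-dimensional search. Every other point is relevant in only a few horizontal and vertical strips, where we recurse.

This gives almost-linear time for every nondegenerate semialgebraic planar cost, and for $\|x-y\|_q^p$ with $p\neq1$. For smooth nondegenerate costs the time is $n^{1+o(1)}\epsilon^{-\eta}$ for every $\eta>0$. The case $p=1$ has a singular Hessian and is not covered. Several ingredients are standard: splitting a Monge matrix at its median (Aggarwal et al., 1987), symmetry arguments for random samples (Clarkson & Shor, 1989), routing flow through blocks (Feder & Motwani, 1995; Cabello et al., 2024), and cost scaling (Gabow & Tarjan, 1989). The new ingredient is the covering theorem.

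## 2 Transport and reduced costs

Let $A,B\subset\mathbb R^2$ and $n=|A|+|B|$. We call points of $A$ *rows* and points of $B$ *columns*. They carry positive integer supplies $\alpha_a$ and demands $\beta_b$ with common total $U\le n^{O(1)}$. A *plan* is a nonnegative matrix $\pi$ with these marginals, and its cost is $c(\pi)=\sum\pi_{ab}c(a,b)$. The minimum, OPT, is attained by an integral plan.

Potentials $u,v$ are *feasible* if all the reduced costs

$$s(a,b)=c(a,b)-u_a-v_b$$

are nonnegative. Every plan satisfies $c(\pi)=s(\pi)+\sum\alpha_au_a+\sum\beta_bv_b$. The duality gap of $(u,v)$ is therefore the optimal transport cost under $s$.

A *block* is a product $A'\times B'$ of rows and columns, and its *size* is $|A'|+|B'|$. Given $t\ge0$, a pair is *tight* if $s(a,b)\le t$. A *$(t,\kappa)$-cover* is a family of blocks, possibly overlapping, that contains every tight pair and no pair with $s(a,b)>\kappa t$.

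Write $H(x,y)=(\partial^2c/\partial y_i\partial x_j)_{ij}$ for the mixed Hessian. A cost is *nondegenerate* if $H$ is invertible. A *patch* consists of finite sets $A\subset X$ and $B\subset Y$, where $X,Y$ are closed axis-parallel rectangles, a cost that is $C^2$ near $X\times Y$, and an invertible matrix $M$ such that, in spectral norm,

$$\|H(x,y)M^{-1}-\mathrm{Id}\|\le 1/4\qquad\text{on }X\times Y. \tag{1}$$

We require the cost of a patch to be semialgebraic, with its graph given by one of a fixed finite list of polynomial formulas in which only the coefficients vary. Constants may depend on this list. By quantifier elimination (Basu et al., 2006), any fixed first-order statement about these costs can be tested with $O(1)$ arithmetic operations and comparisons. Likewise, any subset of $\mathbb R$ defined by a fixed first-order formula has $O(1)$ boundary points. We count arithmetic operations and comparisons, and logarithms are base 2.

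We use two results on directed graphs with $m$ arcs and polynomially bounded integer data. An integral minimum-cost flow can be found in $m^{1+o(1)}$ time (Chen et al., 2022; van den Brand et al., 2023). In the absence of negative cycles, single-source shortest paths can be found in $m\,\mathrm{polylog}(m)$ expected time (Bernstein et al., 2022).

## 3 Block covers

Until Section 3.5 we fix a patch, feasible potentials, and $t\ge0$. We assume that $n$ is large and set

$$\sigma=\lceil(\log n)^{1/5}\rceil,\qquad k=\sigma^3,\qquad K=2^\sigma,\qquad h=\lfloor\log n\rfloor+1 .$$

For rows $a,e$ define

$$F_a(y)=c(a,y)-u_a,\qquad V(a,e)=\{y\in Y: F_a(y)>F_e(y)+t\}.$$

For a column $b$,

$$b\in V(a,e)\iff s(a,b)>s(e,b)+t. \tag{2}$$

In particular, if $(a,b)$ is tight, then $b$ lies in no set $V(a,e)$.

### 3.1 Comparison along a chain

Write $y\le y'$ for the coordinatewise order. An *increasing chain* is a sequence of closed axis-parallel rectangles $C_1,\dots,C_k\subset Y$, called *cells*, such that $y\le y'$ whenever $y\in C_i$ and $y'\in C_{i+1}$. The cells carry disjoint sets of columns $B_i\subset C_i$. A *decreasing chain* is one that becomes increasing when $y_2$ is negated. Negating $y_2$ and the second row of $M$ preserves (1), so it suffices to treat increasing chains.

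Order the rows by $(Ma)_1-(Ma)_2$, breaking ties arbitrarily, and denote this order by $\prec$. A *fiber* is the intersection of $Y$ with a line $y_1+y_2=\text{const}$, oriented in the direction $(1,-1)$.

**Lemma 1** *If $a\prec e$, then $f=F_e-F_a$ is nondecreasing along every fiber, or $f$ is monotone (nondecreasing or nonincreasing) on $Y$ with respect to $\le$.*

*Proof.* Let $z=M(e-a)$, so that $z_1-z_2\ge0$. Since

$$\nabla f(y)=\int_0^1H(a+\theta(e-a),y)M^{-1}z\,d\theta,$$

condition (1) gives $|\nabla f-z|\le|z|/4$ on $Y$. If $z_1-z_2\ge\sqrt2|z|/4$, then $\partial_1f-\partial_2f\ge0$, which is the first alternative. Otherwise $|z_1+z_2|>\sqrt{15/8}\,|z|$. Then $z_1$ and $z_2$ have the same sign, and both exceed $|z|/2$ in absolute value. Both partial derivatives of $f$ have that sign throughout $Y$. □

A set $S$ of rows *eliminates* a row $w$ if $C_i\subset V(w,e)\cup V(w,e')$ for some $i$ and some $e,e'\in S$. In that case $w$ has no tight pair in $B_i$.

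**Lemma 2** *There is a constant $N$ with the following property. Suppose that $e,e'\ne w$ and that $\{e,e'\}$ does not eliminate $w$. Then for all but $N$ indices $i$, the sets $V(w,e)\cap C_i$ and $V(w,e')\cap C_i$ are*

1. *disjoint, if $e$ and $e'$ lie on opposite sides of $w$ in the order $\prec$;*
2. *nested, if they lie on the same side.*

*Proof.* Write $V=V(w,e)$ and $V'=V(w,e')$. Each $C_i$ contains a point $y^i\notin V\cup V'$.

Suppose that $F_w-F_e$ is monotone with respect to $\le$. Its values on $C_2,\dots,C_{k-1}$ lie between its values at $y^1$ and $y^k$, so they are at most $t$. Hence $V$ misses these cells, and both conclusions hold in them. The same argument applies to $e'$.

In the remaining case, Lemma 1 shows that $V$ meets each fiber in a final segment if $e\prec w$, and in an initial segment if $e\succ w$. The same holds for $V'$. Let $\Pi(y)=y_1+y_2$.

For opposite sides, put $T=\Pi(V\cap V')$. On a fiber over $T$, an initial and a final segment overlap, so they cover the fiber. Thus $\Pi(y^i)\notin T$. If $C_i$ meets $V\cap V'$, then $\Pi(C_i)$ contains a point of $T$ and a point outside $T$.

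For the same side, put $T=\Pi(V\setminus V')$. The two segments are nested on each fiber, so $T$ is disjoint from $\Pi(V'\setminus V)$. If $V\cap C_i$ and $V'\cap C_i$ are not nested, then again $\Pi(C_i)$ contains a point of $T$ and a point outside $T$.

In both cases, an exceptional cell projects to an interval of positive length that contains a boundary point of $T$. The intervals $\Pi(C_i)$ have disjoint interiors, so each of the $O(1)$ boundary points accounts for at most two cells. □

### 3.2 Randomized pivot trees

Given a chain and a set $I$ of rows, Algorithm 1 builds one search tree that serves all $k$ cells. The initial call has no bounding rows. Missing bounds are omitted from all sets.

---

**Algorithm 1** Build$(I,l,r)$

**Input:** sorted list $I$; bounds $l\prec I\prec r$, either of which may be missing

1. If both bounds exist, discard each row of $I$ that $\{l,r\}$ eliminates.
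2. If $I$ is empty, return. Otherwise let $w$ be its median, and let $S$ consist of $3\sigma h(\sigma+1)$ independent uniform draws from $I$.
3. If $S\cup\{l,r\}$ eliminates $w$, discard $w$ and go to step 2.
4. Create a node with list $I$, pivot $w$, and bounds $l,r$. Its *guard set* $E$ consists of $l$, $r$, and $\sigma$ fresh independent uniform draws from $I$.
5. Create its children by Build$(\{a\in I:a\prec w\},l,w)$ and Build$(\{a\in I:a\succ w\},w,r)$.

---

Each row is either discarded or becomes the pivot of one node. Depths range from $0$ to $h-1$, and lists at the same depth are disjoint. If the list is kept as two stacks meeting at the median, the running time is $|I|\,\mathrm{polylog}(n)$.

At a node $\nu$, let $E^-$ and $E^+$ be the guards before and after $w$. A row $a\prec w$ in its list is *regular at $(\nu,i)$* if

- **(R1)** $V(a,l)\cap V(a,r)\cap C_i=\emptyset$, whenever both bounds exist;
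- **(R2)** $V(w,a)\cap C_i\subset V(w,e)$ for some $e\in E^-$;
- **(R3)** $V(w,a)\cap V(w,e)\cap C_i=\emptyset$ for every $e\in E^+$.

For $a\succ w$ we exchange $E^-$ and $E^+$. The pivot itself counts as regular.

**Lemma 3** *There is $\mu=\Theta(1/\sigma)$ such that the expected number of triples $(a,\nu,i)$ with $a$ irregular at $(\nu,i)$ is at most $\mu hk|I|$.*

*Proof.* Call a candidate $w$ *safe* if $\sigma+1$ independent draws from the current list, together with the bounds, eliminate it with probability at most $1/\sigma$. An unsafe candidate passes step 3 with probability at most $(1-1/\sigma)^{3\sigma h}\le n^{-3}$. There are at most $n$ candidates, so nodes with unsafe pivots contribute at most $n^{-2}hk|I|$ to the expectation.

Now condition on a node's list, bounds, and safe pivot. Choose $a$ uniformly from the list and $i$ uniformly from $\{1,\dots,k\}$. Then $a$ and the $\sigma$ random guards are exchangeable.

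Let $\mathcal L$ be the event that the conclusion of Lemma 2 holds in $C_i$ for every pair from $(E\cup\{a\})\setminus\{w\}$. By safety and Lemma 2,

$$\Pr(\mathcal L\text{ fails})\le 1/\sigma+N(\sigma+3)^2/k .$$

The event $\mathcal L$ implies (R3), and it is symmetric in the $\sigma+1$ draws. On $\mathcal L$, the sets $V(w,\cdot)\cap C_i$ on each side of $w$ are totally ordered by inclusion. So on each side, at most one draw has a set that is contained in the set of no other draw on that side. By exchangeability,

$$\Pr(\mathcal L\text{ holds and (R2) fails})\le 2/(\sigma+1).$$

Finally, $a$ survived step 1. Lemma 2, applied with $a$ in place of $w$, shows that (R1) fails with probability at most $N/k$.

Since $k=\sigma^3$, these probabilities sum to $O(1/\sigma)$. Summing over nodes, whose lists have total length at most $h|I|$, proves the lemma. □

### 3.3 Routing the columns

For a row $a$ that was not discarded, let $L(a,i)$ be the set of depths of the nodes $\nu$ for which $a$ is irregular at $(\nu,i)$. If $|L(a,i)|\le4\mu h$ for some $i$, choose one such $i$ and put $a$ in the *group* $(i,L(a,i))$.

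For each nonempty group $G=(i,L)$, Algorithm 2 sends every column $b\in B_i$ down the tree from the root. A pivot $w$ of depth $d$ is *low* for $b$ if $s(w,b)\le(d+2)t$. A missing bound is never low. The block of $(G,\nu)$ has as its rows the members of $G$ whose own nodes are proper descendants of $\nu$. Its columns are supplied by the algorithm.

---

**Algorithm 2** Route$(b,\nu)$ for the group $G=(i,L)$

**Input:** column $b\in B_i$; node $\nu$ of depth $d$, with pivot $w$ and bounds $l,r$

If $(w,b)$ is tight, output $\{w\}\times\{b\}$. Then apply the first rule that fits.

1. If $d\in L$, visit both children.
2. If $l$ and $r$ are both low, add $b$ to the block of $(G,\nu)$ and stop.
3. If $w$ is low, visit both children.
4. Visit the left child if $b\in V(w,e)$ for some $e\in E^-$ and for no $e\in E^+$. Visit the right child under the symmetric condition.

---

We say that a cell $C_i$ is *settled* for a row $a$ once every tight pair in $\{a\}\times B_i$ lies in an output block.

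**Lemma 4** *The procedure above takes time $(|I|+\sum_i|B_i|)\,2^{O(h\log\sigma/\sigma)}$, and every pair in an output block has $s\le(h+1)t$. It identifies a settled cell for each row of $I$, with at most $|I|/4$ exceptions in expectation.*

*Proof.* A discarded row has no tight pair in the cell where it was eliminated. A row that is neither discarded nor grouped accounts for more than $4\mu hk$ irregular triples. By Lemma 3, the expected number of such rows is at most $|I|/4$.

Let $a\in G=(i,L)$, and let $(a,b)$ be tight with $b\in B_i$. Follow $b$ along the path to the node of $a$. Rules 1 and 3 keep it on this path, and rule 2 covers $(a,b)$. Under rule 4, the row $a$ is regular and

$$s(w,b)>2t\ge s(a,b)+t .$$

Thus $b\in V(w,a)$ by (2), and (R2) and (R3) send $b$ toward $a$. If $b$ reaches the node of $a$, the pair is output there. Hence $C_i$ is settled for $a$.

Next let $(a,b)$ lie in a block created by rule 2 at depth $d$. By (R1), $b$ lies outside $V(a,l)$ or outside $V(a,r)$. The bounds are low pivots of depth at most $d-1$, so

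$$s(a,b)\le\max\{s(l,b),s(r,b)\}+t\le(d+2)t\le(h+1)t .$$

It remains to count visits. For a fixed column, let $\phi(\nu)\in\{0,1,2\}$ be the number of bounds of $\nu$ that are not low, including missing ones. Consider a depth outside $L$.

- If $\phi(\nu)=0$, rule 2 stops the column.
- Under rule 3, the values of $\phi$ at the two children sum to at most $\phi(\nu)$.
- Under rule 4, at most one child is visited, and its value of $\phi$ equals $\phi(\nu)$. This is clear when $\phi(\nu)=2$. When $\phi(\nu)=1$, suppose that $r$ is the low bound. Then $s(w,b)>(d+2)t\ge s(r,b)+t$, so $b\in V(w,r)$ with $r\in E^+$. The column can only go right, to the child with bounds $w,r$. The case of $l$ is symmetric.

Thus, over a run of consecutive depths outside $L$, a visited node has at most two visited descendants with $\phi>0$ at each depth. It has at most four visited descendants at each depth of the run and at the depth that follows it. There are at most $|L|+1$ runs, and a depth in $L$ at most doubles the number of visits. Each column therefore visits at most $4\cdot8^{|L|}$ nodes per depth for each group.

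The number of possible sets $L$ is at most

$$\sum_{j\le4\mu h}\binom hj\le\Big(\frac{\mathrm e}{4\mu}\Big)^{4\mu h}=2^{O(h\log\sigma/\sigma)} .$$

Each row lies in at most $h$ blocks created by rule 2. All remaining factors are polylogarithmic in $n$ and are absorbed in the stated bound. □

### 3.4 Recursion on strips

Lemma 4 lets us settle a cell for any row that has an entire chain unsettled. The following recursion handles the cells that are left.

**Theorem 1** *For every patch, all feasible potentials, and every $t\ge0$, a $(t,h+1)$-cover of total size*

$$n\,2^{O((\log n)^{4/5}\log\log n)}$$

*can be computed in expected time of the same order.*

*Proof.* Consider a subproblem with rows $A'$ and columns $B'$. The parameters $\sigma,k,K,h$ keep their original values. If $|B'|\le K$, output the tight pairs individually.

Otherwise sort the columns by $y_1$ and divide them into $K$ consecutive *strips* whose sizes differ by at most one. Do the same for $y_2$. The cell $(i,j)$ is the product of the $y_1$-range of the $i$th strip of the first kind and the $y_2$-range of the $j$th strip of the second kind. It carries the columns common to both strips. Any $k$ cells with strictly increasing $i$ and strictly monotone $j$ form a chain. There are at most $2K^{2k}$ such chains.

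Initially all cells are *open* for every row. Process the chains one at a time. For each chain, apply Lemma 4 to the rows for which all $k$ cells are open, and close the settled cells that it identifies. Repeat until no such row remains. The expected number of remaining rows drops by a factor of four in each round, so the expected number of rounds is $O(\log n)$.

Afterwards, no row has $k$ open cells that form one of these chains. For each row, choose a maximal set of open cells with pairwise distinct first indices and pairwise distinct second indices. A sequence of more than $(k-1)^2$ distinct numbers has a monotone subsequence of length $k$ (Erdős & Szekeres, 1935), so this set has at most $(k-1)^2$ cells. By maximality, the at most $2k^2$ strips through them contain all open cells of the row. Send the row to these strips, and recurse on each of the $2K$ strips.

Every tight pair is either covered or passed to a subproblem, so the output is a cover. Each strip has at most $2|B'|/K$ columns, and the recursion depth is $O(h/\sigma)$. At each level a column is copied twice and a row at most $2k^2$ times. The subproblems therefore have total size $n\,2^{O(h\log\sigma/\sigma)}$. The expected work on a subproblem is its size times

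$$K^{O(k)}\,2^{O(h\log\sigma/\sigma)}=2^{O(\sigma^4+h\log\sigma/\sigma)} .$$

Our choice of $\sigma$ gives the time bound. Restarting whenever the work exceeds twice this bound makes the size bound hold with certainty. □

The same search computes the discrete $c$-transform, that is, additively weighted nearest neighbors. The standard fast method for this task assumes a separable cost on a grid (Jacobs & Léger, 2020).

**Corollary 1** *Given a patch and arbitrary numbers $u_a$, a row minimizing $c(a,b)-u_a$ can be found for every column $b$ in total expected time $n^{1+o(1)}$.*

*Proof.* Take $t=0$. The sets $V(a,e)$ and Algorithm 1 do not involve $v$. In Algorithm 2, record every visited pivot as a candidate for $b$, and use only rules 1 and 4. In the base case of the recursion, record all pairs.

Let $a$ be a minimizer for $b$. Then $a$ is never eliminated in the cell of $b$. If $a$ is grouped in that cell and $b$ meets a pivot $w$ that is not a minimizer, then $b\in V(w,a)$, so $b$ continues toward $a$. Thus closing this cell for $a$ records some minimizer. If the cell stays open, $(a,b)$ passes to a subproblem. Each column visits at most $2^{|L|}$ nodes per depth for each group, and the time analysis is unchanged. □

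### 3.5 Optimization

A cover approximates the reduced costs only within a logarithmic factor. This suffices to shrink the duality gap geometrically.

**Theorem 2** *Suppose that the costs lie in $[0,C]$ and that $A\times B$ is partitioned into nonempty patches of total size $W$. Each patch may use its own coordinates and its own formula for the given costs. For $0<\delta\le C$, an integral plan of cost at most $\mathrm{OPT}+\delta$ can be computed in expected time $Wn^{o(1)}\log(2C/\delta)$.*

*Proof.* Let $\kappa=h+1$. Applying Theorem 1 to each patch gives a $(t,\kappa)$-cover of the whole instance, of size $Wn^{o(1)}$. Note that $n\le W\le n^2$.

We maintain feasible potentials and an upper bound $\gamma$ on their duality gap $g$. Initially $u=v=0$ and $\gamma=CU$.

In one iteration, let $t_0$ be the largest power of two that is at most $\gamma/(2\kappa U)$. Put $t_j=2^jt_0$, and let $J=O(\log n)$ be the least index with $t_J>\gamma$. Compute a $(t_j,\kappa)$-cover for each $0\le j\le J$.

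Form a network on $A\cup B$ with one additional *hub* for each block. Arcs from the rows of a block to its hub cost $0$. Arcs from the hub to its columns cost $t_{j-1}$ for a block of level $j\ge1$, and $0$ for a block of level $0$. Add one last hub for $A\times B$, with outgoing cost $t_J$. Give every arc capacity $U+1$, which is never reached. In units of $t_0$, all costs are integers of size $O(\kappa U)$. Compute an integral minimum-cost flow, and call its cost $\hat g$.

Every pair $(a,b)$ has a route of cost at most $s(a,b)$. Use level $0$ if $s\le t_0$, level $j$ if $t_{j-1}<s\le t_j$, and the last hub if $s>t_J$. Therefore

$$\hat g\le g\le\gamma<t_J ,$$

and the integral flow avoids the last hub. A route of cost $x$ through any other hub joins a pair with $s\le2\kappa x+\kappa t_0$. Pairing inflow with outflow greedily at each hub gives, in linear time, an integral plan $\pi$ with

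$$g\le s(\pi)\le2\kappa\hat g+\kappa t_0U\le2\kappa\hat g+\gamma/2 . \tag{3}$$

In particular, $c(\pi)-\mathrm{OPT}=s(\pi)-g\le3\kappa\gamma$.

The residual network has no negative cycle. Shortest paths from an added source give labels $\psi$ such that $\psi(\text{head})-\psi(\text{tail})$ is at most the cost of each arc, with equality on arcs that carry flow. Hence $\psi(b)-\psi(a)\le s(a,b)$ for every pair, and

$$\sum_b\beta_b\psi(b)-\sum_a\alpha_a\psi(a)=\hat g .$$

Replace $u_a$ by $u_a-\psi(a)$ and $v_b$ by $v_b+\psi(b)$. The new potentials are feasible, and by (3) their gap is

$$g-\hat g\le\Big(1-\frac1{2\kappa}\Big)g+\frac{\gamma}{4\kappa}\le\Big(1-\frac1{4\kappa}\Big)\gamma .$$

Take the right side as the new $\gamma$. After $O(\kappa\log(\kappa CU/\delta))$ iterations we have $3\kappa\gamma\le\delta$, and we return the plan from the next iteration. Each iteration takes expected time $Wn^{o(1)}$. □

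## 4 Applications

We apply Theorem 2 first to powers of norms, which can be singular where coordinates of $x$ and $y$ agree, and then to general nondegenerate costs. The last subsection shows that the hypotheses of the covering theorem cannot be dropped.

### 4.1 Wasserstein distances

We separate the singularities by applying the dual-tree, or well-separated pair, recursion (Callahan & Kosaraju, 1995; Gray & Moore, 2000) to each coordinate.

**Theorem 3** *Fix rational numbers $q>1$ and $p>0$ with $p\ne1$. Let $A,B\subset\{1,\dots,\Delta\}^2$ and $c(x,y)=\|x-y\|_q^p$. For $0<\epsilon\le1/2$, an integral plan of cost at most $(1+\epsilon)\mathrm{OPT}$ can be computed in*

$$n^{1+o(1)}\log^{O(1)}(\Delta/\epsilon)$$

*expected bit operations. If $q$ and $p/q$ are integers, an optimal plan can be computed in $n^{1+o(1)}\log^{O(1)}(2\Delta)$ expected bit operations.*

*Proof.* Let $\lambda>0$ be a small constant depending on $p$ and $q$. Start with two copies of a dyadic interval containing $\{1,\dots,\Delta\}$. Recursively halve both intervals and form the four pairs of halves. Stop when both are singletons, or when their distance is at least $1/\lambda$ times their length. At each level an interval is paired with $O(1/\lambda)$ others.

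Taking products over the two coordinates partitions $A\times B$ into blocks, with each point in $O(\log^2 2\Delta)$ of them. On the pair of rectangles of a block, each coordinate of $z=x-y$ either vanishes identically, or has constant sign and varies by a factor of $1+O(\lambda)$.

Suppose that neither coordinate vanishes. Put

$$S=|z_1|^q+|z_2|^q,\qquad D=\mathrm{diag}(|z_i|^{q/2-1}),\qquad \omega_i=\mathrm{sign}(z_i)\,|z_i|^{q/2}/\sqrt S .$$

Direct differentiation gives

$$H=-p\,S^{p/q-1}\,D\,\big[(q-1)\mathrm{Id}+(p-q)\omega\omega^{T}\big]\,D .$$

Since $\omega$ is a unit vector, the bracketed matrix has eigenvalues $q-1$ and $p-1$. Its inverse is therefore bounded by a constant. On the block, it varies by $O(\lambda)$, while $S$ and the diagonal entries of $D$ vary by factors of $1+O(\lambda)$.

Let $D_0$ be a rational diagonal matrix within a factor $1+\lambda$ of one value of $D$, and use the coordinates $D_0x$ and $D_0y$. The mixed Hessian becomes $D_0^{-1}HD_0^{-1}$. Let $M$ be a rational approximation, with relative error $\lambda$, to one value of this matrix. The left side of (1) is then $O(\lambda)$, so the block is a patch.

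Suppose next that $x_2=y_2=\theta$ on the block while $z_1\ne0$. Use the formula $|x_1-y_1|^p+(x_2-\theta)(y_2-\theta)$, which agrees with $c$ there. Its mixed Hessian is $\mathrm{diag}(-p(p-1)|z_1|^{p-2},1)$, so (1) holds for a diagonal $M$. The other coordinate is symmetric. If both coordinates vanish, the block is a single pair $(\theta,\theta)$ with $\theta\in\mathbb R^2$, and we use $\langle x-\theta,y-\theta\rangle$.

All these formulas are semialgebraic, because $p$ and $q$ are rational. Apply Theorem 2 with $W=O(n\log^2 2\Delta)$, $C=(2\Delta)^p$, and $\delta=\epsilon$. Every integral plan has cost $0$ or at least $1$, so additive error $\epsilon$ implies relative error $\epsilon$. If the costs are integers, $\delta=1/2$ gives an optimal plan.

Finally, the scalings, matrices, thresholds, and potentials are rationals with $\log^{O(1)}(n\Delta/\epsilon)$ bits. Costs enter only through tests that evaluate signs of fixed polynomials in these numbers and the coordinates. This gives the bit bound. □

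### 4.2 General nondegenerate costs

**Theorem 4** *Fix compact rectangles $X,Y\subset\mathbb R^2$ and a cost $c$ that is $C^2$ and nondegenerate near $X\times Y$. For $A\subset X$, $B\subset Y$, and $0<\epsilon\le1/2$, an integral plan of cost at most $\mathrm{OPT}+\epsilon U$ can be computed in expected time*

1. *$n^{1+o(1)}\log(1/\epsilon)$, if $c$ is semialgebraic;*
2. *$n^{1+o(1)}\epsilon^{-\eta}$ for every fixed $\eta>0$, if $c$ is $C^\infty$ and each of its derivatives can be evaluated in constant time.*

*Proof.* Adding a constant, we may assume that $c\ge1$. By compactness, $H$ is uniformly continuous and $H^{-1}$ is bounded. Cutting $X$ and $Y$ into sufficiently small rectangles of constant size makes (1) hold on every product, with $M$ equal to one value of $H$. Theorem 2 with $W=O(n)$ and $\delta=\epsilon$ gives the first claim.

For the second claim, fix an integer $m\ge2$ with $2/(m+1)<\eta$. Cut both rectangles into pieces whose sides are at most $\rho$, a small constant multiple of $\epsilon^{1/(m+1)}$. On each product, replace $c$ by its Taylor polynomial of degree $m$ at the center. This changes costs by at most $\epsilon/4$. The polynomial's mixed Hessian is within $O(\rho)$ of $H$ at the center, so each product is a patch. The total size is $O(n\rho^{-2})$. Apply Theorem 2 with $\delta=\epsilon/2$. The resulting error for $c$ is at most $\epsilon/2+\epsilon U/2\le\epsilon U$. □

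### 4.3 Limits of block covers

**Proposition 1** *There are polynomial costs on bounded domains, one degenerate in $\mathbb R^2$ and one nondegenerate in $\mathbb R^3$, for which some instances with feasible potentials require $(0,\kappa)$-covers of total size $\Omega(n^{4/3})$, for every $\kappa$.*

*Proof.* Let $c_0(x,y)=(x_2-y_1x_1-y_2)^2$ and $u=v=0$. A pair has reduced cost zero exactly when the point $x$ lies on the line with slope $y_1$ and intercept $y_2$.

Use the standard incidence example. Take the points $(i/m,j/m^2)$ with $1\le i\le m$ and $1\le j\le2m^2$. Take the lines with slopes $i/m$ and intercepts $j/m^2$ for $1\le i\le m$ and $1\le j\le m^2$. Then $n=3m^3$, and there are $m^4$ incidences. Two points lie on at most one common line, so every block of incident pairs has a single row or a single column. The total size of a cover is therefore at least $m^4$.

In $\mathbb R^3$, the cost $c_0+x_3y_1+x_1y_3$ has a mixed Hessian of determinant $2$ everywhere. It agrees with $c_0$ when $x_3=y_3=0$, so the same instance applies. □

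## 5 Summary and future work

For nondegenerate semialgebraic costs in the plane, the pairs of small reduced cost can be covered by blocks of almost-linear total size, losing a logarithmic factor in the threshold. These covers give almost-linear algorithms for high-accuracy transport, including the costs $\|x-y\|_q^p$ with $p\ne1$, and the same search gives exact $c$-transforms.

The algorithms are randomized, and their subpolynomial factors are too large for practical use. Natural next steps are to remove the randomization, to reduce those factors to polylogarithms, and to obtain logarithmic dependence on accuracy for all smooth costs. Proposition 1 rules out a direct extension to all nondegenerate costs in three dimensions, and the optimal cover size there remains to be determined.
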